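\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\K}{\mathcal K}
\newcommand{\B}{\mathcal B}
\newcommand{\nn}{\mathbf n}
\newcommand{\eps}{\epsilon}

\begin{document}
\title[Long time derivation of the binary-ternary Boltzmann equation]{Long time derivation of the binary-ternary Boltzmann equation for a gas of hard spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper derives the binary-ternary Boltzmann equation from a deterministic gas of hard spheres with binary and ternary collisions. The derivation holds in every dimension $d\geq2$ and on every finite time interval on which the equation has a solution bounded by a Maxwellian. Earlier derivations were restricted to short times and started from a formal BBGKY hierarchy. We work with the particle system itself and prove that its correlation functions converge in $L^1$. The proof combines a probabilistic version of the Kaniel--Shinbrot iteration with a volume estimate for collision histories, which comes from the convexity of the excluded regions.
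\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The Boltzmann equation describes a gas so dilute that only collisions of two particles matter. Lanford \cite{lanford} derived it from hard sphere dynamics for a short time; see also \cite{GST}. For denser gases, Ampatzoglou and Pavlovi\'c \cite{AP1} proposed adding collisions of three particles. This leads to the binary-ternary Boltzmann equation
\begin{equation}\label{BE}
\partial_tf+v\cdot\nabla_xf=Q_2(f,f)+Q_3(f,f,f),\qquad f(0)=f_0.
\end{equation}
In \cite{AP2} they proved that, for a short time, solutions of a BBGKY hierarchy with both kinds of collisions converge to solutions of the corresponding Boltzmann hierarchy. With Warner \cite{APW} they extended this to symmetric collisions of any order, again for a short time. The equation itself is studied in \cite{AGPT1,AGPT2}.

For binary collisions, Deng, Hani and Ma \cite{DHM} removed the time restriction: their derivation holds as long as the kinetic solution is regular. It was extended to short-range potentials in \cite{OAI,DJW}. In these works, encounters of three particles are error terms. To our knowledge, \eqref{BE} had not been derived beyond Lanford's time. Here we derive it on the whole regular lifespan of its solution.

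\subsection{Challenges of a long time derivation with ternary interactions}
As in \cite{AP2}, the diameter $\eps_2$ and the interaction zone $\eps_3$ are tied to the typical number $N$ of particles by
\begin{equation}\label{scaling}
N\eps_2^{d-1}=\alpha_2,\qquad N^2\eps_3^{2d-1}=\alpha_3,
\end{equation}
where $\alpha_2,\alpha_3>0$ are fixed. The first challenge is the classical one: the sum over collision trees converges absolutely only for a short time.

The second challenge is present even for short times. The hierarchies in \cite{AP2,APW} have no term for a ternary collision of two observed particles with one unobserved particle. Such collisions do occur. While two particles are within distance of order $\eps_3$, a third one hits them at a rate of order
\[
\lambda:=N\eps_3^{d-1}=\alpha_3^{1/2}\eps_3^{-1/2}\longrightarrow\infty.
\]
A pair with small relative velocity stays close for a long time, so its contribution is not controlled by the usual $L^\infty$ estimates. We have to show that such pairs are rare enough to compensate for $\lambda$, even when they are produced by recollisions.

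\subsection{Dynamics of finitely many particles}\label{sub:dyn}
Each particle has a position, a velocity and a constant label $\theta\in[0,1]$. The labels only serve to decide which particle of a triplet is central. To $k\in\{2,3\}$ particles with positions $X=(x_1,\dots,x_k)$ we associate a vector $LX\in\R^D$, where $D=d(k-1)$. For $k=2$ we set $LX=x_2-x_1$. For $k=3$ we allow any one of the following models.
\begin{itemize}
\item[(O)] $LX=(x_j-x_i,x_l-x_i)/\sqrt2$, where $i$ has the smallest label. After the particles are numbered by increasing label, this is the dynamics of \cite{AP2}.
\item[(C)] The same formula, where the labels are placed on the circle $\R/\mathbb Z$ and $i$ is opposite to the longest of the three arcs.
\item[(S)] $|LX|^2=\sum_{i<j}|x_i-x_j|^2$. This is the ternary interaction of \cite{APW}.
\end{itemize}
In all cases $L$ is one of finitely many $(k-1)\times k$ matrices acting on $(\R^d)^k$, and its kernel consists of the common translations.

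A configuration is \emph{admissible} if $|LX|\geq\eps_k$ for all pairs and triplets. Particles move freely until equality holds for some pair or triplet. Its velocities $V$ are then replaced by
\begin{equation}\label{law}
V'=V-2\langle V,\nn\rangle\nn,\qquad \nn=\frac{L^*\omega}{|L^*\omega|},\qquad \omega=\frac{LX}{\eps_k}\in\mathbb S^{D-1}.
\end{equation}
In model (O), these are the collisional laws of \cite{AP2}. They conserve momentum and energy.

\subsection{The binary-ternary Boltzmann equation}
Define $J_L$ by $dx_2\cdots dx_k=J_L\,d(LX)$ at fixed $x_1$. The collisional operators in \eqref{BE}, evaluated at $(x,v_1,\theta_1)$, are
\begin{equation}\label{Q}
Q_k=\frac{\alpha_k}{(k-1)!}\int J_L\,(\omega\cdot LV)_+\Big(\prod_{i=1}^kf(x,v_i',\theta_i)-\prod_{i=1}^kf(x,v_i,\theta_i)\Big)\,d\omega\prod_{i=2}^kdv_i\,d\theta_i .
\end{equation}
We split $Q_2+Q_3=Q^+(f)-\nu(f)f$ into gain and loss.

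In models (C) and (S), solutions with label-independent data do not depend on the label. In (C) each particle is central with probability $1/3$, which gives a symmetrized operator of the kind studied in \cite{AGPT2}. In (O) a particle with label $\theta$ is central with probability $(1-\theta)^2$, so the labels persist in the limit. The operator in the introduction of \cite{AP2}, where the observed particle is always central, is the one felt at $\theta=0$.

\subsection{Strategy of the derivation and statement of the main result}
We first state the result informally; see Theorem \ref{main} for the precise form.

\smallskip
\noindent\textbf{\textit{Statement of the main result}:} \textit{Suppose that \eqref{BE} has a solution $f$ on $[0,T]$ which is bounded by a Maxwellian. Start the gas from independent particles of law $f_0$, conditioned to be admissible. Then, in the scaling \eqref{scaling}, its $s$-particle correlation function converges in $L^1$ to $f(t)^{\otimes s}$, uniformly on $[0,T]$.}
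\smallskip

No smallness of $T$ or of $f_0$ is required. We obtain no rate of convergence, and we do not treat the collisions of order four and higher of \cite{APW}.

Unlike \cite{DHM,OAI,DJW}, we use no expansion with signs. We show directly that no particle acquires a large collision history. Histories are close to the backward clusters of \cite{APST}. A possible history occurs only if no other particle interrupts it, and an interruption occurs only if it is not interrupted in turn. Stopping this alternation at depth $m$ gives a local criterion, called $m$-freeness. Its probabilities follow the iteration of Kaniel and Shinbrot \cite{KS} and converge to those given by $f$. As in Weitz's recursion \cite{weitz}, particles already used are removed at each step.

Most collisions of a large history lie in subtrees of bounded size. If these subtrees are $m$-free, they carry the damping of the Boltzmann equation, and the history is exponentially unlikely.

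\subsection{Difficulties faced in the proof of the main result}
\begin{enumerate}[(I)]
\item \textbf{Nearby large histories.} The local criterion can fail when another large history passes nearby. We then add that history to the object being counted, and repeat. A first passage argument shows that this process stops at size $O(\log N)$. See Section \ref{sec:webs}.
\item \textbf{Slow pairs.} The excluded regions are convex. For a fixed collision pattern and fixed starting points, the map from initial to final velocities is therefore injective, and Sinai's curvature formula \cite{sinai} shows that it expands volume. Uniqueness by convexity is also the basis of \cite{BFK}. This expansion compensates for $\lambda$. See Proposition \ref{volume}.
\item \textbf{Many recollisions.} We show in Section \ref{sec:recoll} that a history of size $O(\log N)$ contains a bounded number of recollisions. One step keeps collision parameters unrevealed until their first use, as in the exposure argument of \cite{OAI}.
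\end{enumerate}

\subsection{Notation}
\begin{itemize}
\item Constants $C,c>0$ depend only on $d$, the model and the hypotheses of Theorem \ref{main}. Other dependence is indicated. We take $N$ large after all constants have been fixed.
\item We write $\eps=\eps_3$, $\eta=\eps^{1/10}$, $R=(\log N)^2$ and $K_*=(\log N)^{3/4}$. Note that $(\log N)^{CK_*}=N^{o(1)}$.
\item Two points are \emph{close} if their distance is at most $C_0\eps$. The constant $C_0$ is chosen so that $|LX|\leq\eps_k$ forces the $k$ points to be pairwise close.
\end{itemize}

\section{Collisional transformations and diagrams}

\subsection{The flow}
\begin{lemma}\label{BFK}
The number of collisions along a trajectory of $q$ particles is bounded in terms of $q$, uniformly in $\eps_2\leq\eps_3$.
\end{lemma}
\begin{proof}
We use the theorem of Burago, Ferleger and Kononenko \cite{BFK} in the form \cite[Theorem 2.6.1]{AKP}. It concerns a Euclidean billiard whose walls are finitely many convex bodies with a common interior point. Suppose that every intersection of walls contains, at each of its points, a small circular cone of a fixed aperture with tip at that point. Then the number of collisions is bounded in terms of the aperture and the number of walls.

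Our walls are the sets $\{|LX|\leq\eps_k\}\subset\R^{dq}$, and the origin is interior to all of them. Let $X$ belong to each wall of some family. Group the particles connected by the binary walls of the family, and let $X^{(2)}$ be obtained by moving each group to its barycenter. Define $X^{(3)}$ in the same way, using all walls of the family. The vectors $\xi_k=(X^{(k)}-X)/\eps_k$ are bounded in terms of $q$. For $C_q$ large, the derivative of $|LX|$ along $\xi_2+C_q\xi_3$ is at most $-1$ for every wall of the family whose boundary contains $X$. This gives the required cone.
\end{proof}

Tangent lines form a null set, and two distinct walls meet in a set of zero surface measure. By Lemma \ref{BFK} and formula \eqref{flux} below, the flow is therefore defined for almost all data, with transversal collisions at distinct times. See also \cite[Section 3]{AP2}.

\subsection{Contacts}
A \emph{line} is a free trajectory $t\mapsto y+tv$ with a label. We identify it with $z=(y,v,\theta)$, and we keep the labels fixed in volume computations. Lines of $k$ distinct particles form a \emph{contact} at time $t\in(0,T]$ if $|LX(t)|=\eps_k$ and $\omega\cdot u<0$, where $u=LV$. There is at most one such time. These $k$ lines are the \emph{inputs}. The lines leaving $X(t)$ with velocities $V'$ are the \emph{outputs}, and $(t,\omega,u)$ are the \emph{data}.

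Let $H=(\ker L)^\perp$, let $r$ be the length of the projection of $V$ on $H$, and let $b=-\langle V,\nn\rangle\leq r$. A contact is \emph{slow} if it is ternary and two of its inputs have velocities within $\eta$ of each other.

Any two of the $2k$ lines of a contact differ, in the coordinates $(y,v)$, by
\begin{equation}\label{increment}
(\eps_k\xi-t\Delta,\ \Delta).
\end{equation}
Here $\xi=\xi(\omega)$ is linear, and $\Delta=\Delta(\omega,u)$ is linear in $u$, analytic in $\omega$, covariant under rotations and not identically zero. Computing the flux of $LX$ through the sphere of radius $\eps_k$ gives, for the inputs,
\begin{equation}\label{flux}
N^{k-1}dz_1\cdots dz_k=dz\,d\mu,\qquad d\mu=\alpha_kJ_L^2\,(\omega\cdot u)_-\,dt\,d\omega\,du .
\end{equation}
By \eqref{increment}, $z$ can be any one of the $2k$ lines. The same formula holds for the outputs, so a contact preserves Lebesgue measure. When speeds are at most $R$ we have $\mu\leq CR\bar\mu$, where $\bar\mu$ is the measure $dt\,d\omega\,du$ restricted to $|u|\leq CR$.

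\subsection{Diagrams}
\begin{definition}
A \emph{diagram} is a finite set of particles and contacts, in which every input is the initial line of a particle or an output of an earlier contact. Lines are told apart by their ancestry. A line may be an input of several contacts, and admissibility is not required. The \emph{graph} of the diagram joins each contact to its $2k$ lines. The \emph{type} records this graph, the roles of the lines at each contact, and the matrices $L$.

A diagram is \emph{physical} if each line is an input at most once. A \emph{split} of a physical diagram is a contact with at least two outputs that are used as inputs. The \emph{history} of a line or a contact is the diagram formed by it and its ancestors.

A \emph{collision tree} $\K$ is the history of a line, called its \emph{root}, whose graph has no cycle and which has no slow contact. We write $|\K|$ for its number of contacts. When $\K$ is observed until time $t$, its \emph{segments} are its inputs, each taken from its start to the contact that uses it, together with the root, taken from its start to $t$.
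\end{definition}

Collisions of the gas are called \emph{true} collisions. A union of histories of true collisions is a physical diagram.

\subsection{Integration along a listing}\label{sub:listing}
A \emph{listing} orders the contacts so that each comes after its ancestors. The contacts listed before a given one divide the diagram into components. The given contact is a \emph{full merge} if its inputs lie in distinct components, and it is \emph{closed} if they lie in a single component. Otherwise it is a \emph{partial merge}, which joins a pair of lines from one component to a third line from another.

Each component can be translated and boosted without changing the data of its contacts. Thus any one of its lines is a free variable with Lebesgue measure. At a full merge, \eqref{flux} replaces $k$ free lines by one free line and the data of the contact. A closed contact introduces no new variable.

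At a partial merge, fix the pair and put $\varrho=|\nn_3|$, where $3$ is the third particle. At time $t$ this particle lies on a sphere of radius comparable to $\eps\varrho$, which it crosses with normal speed $b/\varrho$. Hence
\begin{equation}\label{partial}
N\,dz_3\leq C\lambda\,\varrho^{d-2}\,b\;dt\,d\xi\,dv_3,\qquad \xi\in\mathbb S^{d-1}.
\end{equation}
If the contact is not slow, the pair is close for a time at most $C\eps/\eta$. In that case \eqref{partial} has total mass at most $R^C\eps^{2/5}$.

These substitutions remain valid if one component is held fixed. They can also be made at fixed velocities, using translations only. Each full merge, and each partial merge that is not slow, then costs at most $R^C$.

\section{Convergence statement}

The initial state is grand canonical. It is the Poisson process of intensity $Nf_0$ on $\R^{2d}\times[0,1]$, conditioned to be admissible. The correlation functions are defined by
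\[
\int\phi\,F_N^{(s)}(t)=N^{-s}\,\E\sum_{i_1,\dots,i_s\text{ distinct}}\phi\big(z_{i_1}(t),\dots,z_{i_s}(t)\big).
\]

\begin{theorem}[Convergence]\label{main}
Let $d\geq2$ and $T,M,\beta>0$, and consider any of the models {\rm(O)}, {\rm(C)}, {\rm(S)}. Let $f_0$ be a probability density such that
\[
\int|x|f_0<\infty,\qquad \lim_{h\to0}\ \sup_{x,v,\theta}|f_0(x+h,v,\theta)-f_0(x,v,\theta)|=0.
\]
Assume that \eqref{BE} has a mild solution on $[0,T]$ with $0\leq f\leq Me^{-\beta|v|^2}$. Then, in the scaling \eqref{scaling}, for every $s\geq1$,
\[
\lim_{N\to\infty}\ \sup_{0\leq t\leq T}\big\|F_N^{(s)}(t)-f(t)^{\otimes s}\big\|_{L^1}=0 .
\]
Moreover, with probability $1-O(N^{-1})$, the history of every collision in $[0,T]$ contains $O(\log N)$ collisions.
\end{theorem}

The rest of the paper proves this theorem. We start with two reductions.

The initial correlation functions are at most $f_0^{\otimes s}$. So, with probability $1-O(N^{-2})$, all particles start with $|x|\leq N^3$ and $|v|\leq\log N$. Conditioning on the second event changes $F_N^{(s)}$ by $o(1)$ in $L^1$. We therefore replace $f_0$ by $f_01_{|v|\leq\log N}$ in the particle system, without changing notation. By conservation of energy, all speeds below are then at most $R$.

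Let $\Pi$ be the unconditioned Poisson process. Flag its particles independently with probability $C\eps^{1/2}$. A particle is \emph{fragile} if it is flagged or is close at time $0$ to another particle of $\Pi$. The next lemma is a standard thinning construction; compare \cite{LO}.

\begin{lemma}\label{thinning}
The initial state of the gas can be realized as a subset of $\Pi$ which contains every particle that is not fragile.
\end{lemma}
\begin{proof}
Give the particles independent uniform arrival times $\sigma\in[0,1]$. For a configuration $\Omega$ put
\[
\mathcal Z(\sigma,\Omega)=\sum_{p\geq0}\frac{(N(1-\sigma))^p}{p!}\int f_0^{\otimes p}\,1[\Omega+Z_p\text{ is admissible}]\,dZ_p .
\]
Keep a particle $z$ arriving at time $\sigma$ with probability $\mathcal Z(\sigma,\Omega+z)/\mathcal Z(\sigma,\Omega)$, where $\Omega$ is the set kept so far. The total rate of acceptance is $-\partial_\sigma\log\mathcal Z(\sigma,\Omega)$. The density of the kept sequence therefore telescopes to $\prod Nf_0(z_i)\,1[\text{admissible}]/\mathcal Z(0,\emptyset)$, which is the required law.

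If no point of $\Omega$ is close to $z$, then the rejection probability is at most $N\int f_0(z')1[z'\text{ is close to }z]\,dz'\leq C\eps^{1/2}$. Use the same uniform variable for the rejection and for the flag.
\end{proof}

We use the Mecke formula \cite[Chapter 4]{LP} throughout. It says that the expected sum over $p$-tuples of distinct particles of $\Pi$ is an integral against $N^pf_0^{\otimes p}$, in which the remaining particles form a copy of $\Pi$.

By \eqref{flux}, the expected number of collision trees in $\Pi$ with root in $dz$ has the form $N\,dz\,w_z(d\K)$. The measure $w_z$ has a factor $f_0$ for each particle and a factor $\mu/(k-1)!$ for each contact.

\section{Geometric estimates}

\subsection{Estimates for one contact}
A set of data is \emph{negligible} if its $\bar\mu$-measure is at most $\eps^c$.

\begin{lemma}\label{spread}
Let $e\neq e'$ be lines of one contact. Fix $e'$ and an arbitrary line $\gamma$. The following events are negligible, uniformly in $e'$ and $\gamma$.
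\begin{enumerate}[(i)]
\item $|v_e-v_\gamma|\leq\eta^{1/2}$.
\item The line $e$ is close to $\gamma$ at a time $t'$ with $|t'-t|\geq\eta$. If $|v_{e'}-v_\gamma|\geq\eta^{1/2}$, the restriction on $t'$ can be dropped.
\item Two lines of the contact are close at time $0$, or at a time $t'$ with $|t'-t|\geq\eta$.
\item Some lines of the contact are all the inputs of another contact.
\end{enumerate}
\end{lemma}
\begin{proof}
For a nonzero analytic function $P$ on a connected compact analytic manifold, the set $\{|P|\leq\delta\}$ has measure at most $C\delta^c$. By homogeneity, $\bar\mu\{|\Delta|\leq\delta\}\leq R^C\delta^c$. By covariance, the direction of $\Delta$ is uniform and independent of $|\Delta|$. A cylinder of radius $\delta$ covers a fraction at most $C\delta^{1/4}$ of a sphere of radius at least $\delta^{1/2}$. So $\Delta$ lies in a given cylinder of radius $\delta$ on a set of measure at most $R^C\delta^c$. This proves (i).

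In (ii), the vector $v_{e'}+\Delta-v_\gamma$ lies within $C\eps/\eta$ of the axis spanned by $x_{e'}(t)-x_\gamma(t)$, and the same bound applies. If instead $|t'-t|\leq\eta$, then $e'$ is within $CR\eta$ of $\gamma$ at time $t$. Under the extra assumption, this confines $t$ to an interval of length $CR\eta^{1/2}$. In (iii), either $t\leq\eta$ or $|\Delta|\leq C\eps/\eta$.

For (iv), suppose first that the second contact involves the same $k$ particles. It must use an output, so it occurs after $t$. Along its inputs, $|LX|$ is a convex function of time that equals $\eps_k$ at $t$. It cannot decrease through $\eps_k$ later, so this case is impossible.

The only other case is a binary contact between two lines of a ternary one. It requires $|\xi\wedge\Delta|\leq CR\eps_2/\eps_3$, and $\eps_2/\eps_3\leq\eps^c$. The function $\xi\wedge\Delta$ is not identically zero. Indeed, when $\omega\cdot u=0$ the outputs equal the inputs, and for generic $\omega$ the relative velocity of the two particles is still arbitrary.
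\end{proof}

\subsection{Estimates for small diagrams}
Let $\K$ be a collision tree with a prescribed root and $|\K|\leq K_*$. It may consist of the root alone. Let $\B$ be a set of at most $(\log N)^2$ prescribed lines.

\begin{definition}
An \emph{extension} of $\K$ adds new particles and a list of at most $K_*$ new contacts, which may also use lines of $\B$ as inputs. We require the following.
\begin{enumerate}[(a)]
\item The graph formed by $\K$ and the new contacts is connected.
\item No new contact is a slow merge when $\K\cup\B$ is treated as one component.
\item If $\B\neq\emptyset$, there is a new contact, and all new contacts precede the last contact of $\K$ by at least $\eta$.
\end{enumerate}
The extension is \emph{defective} if this graph has a cycle, contains a line of $\B$, or contains a fragile particle. An unflagged fragile particle comes with a close neighbor. This neighbor may belong to the graph or to $\B$, or it may be one more new particle.
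\end{definition}

The \emph{weight} of a family of extensions is obtained by summing over types, and integrating the data of $\K$ against $\bar\mu$ and each new particle against $2Nf_0\,dz$.

\begin{proposition}\label{small}
Uniformly in the root and in $\B$, the extensions have total weight $N^{o(1)}$. The defective ones have total weight at most $\eps^c$.
\end{proposition}
\begin{proof}
There are $N^{o(1)}$ listed types. Integrate as in Subsection \ref{sub:listing}, with $\K\cup\B$ held fixed. Each merge costs at most $R^C$, which proves the first claim. A partial merge gains $\eps^{2/5}$, so we may assume that there is none.

Now consider the components of the graph itself, without joining $\K$ to $\B$. Suppose that some closed contact has an input in a component containing no line of $\B$, and take the first such contact. At that stage this component is a tree. Root it at the root of $\K$ if it contains $\K$, and at any line otherwise. Its lines are generated from the root by adding the independent increments \eqref{increment}.

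$\bullet$ \emph{All inputs lie in this tree.} If they belong to a single earlier contact, use Lemma \ref{spread}(iv). Otherwise two of them, $e$ and $\gamma$, belong to no common earlier contact. Let $e$ be at least as far from the root as $\gamma$, and let $e'$ be the line from which $e$ is generated. Then $e'\neq\gamma$, and $\gamma$ does not depend on the contact generating $e$. The difference $v_{e'}-v_\gamma$ is a nonempty sum of independent increments. By (i), it exceeds $\eta^{1/2}$ outside a negligible set. Now apply (ii).

$\bullet$ \emph{Some input $\gamma$ lies outside this tree.} Then the tree contains $\K$, and $\gamma$ does not depend on its data. Let $e$ be an input in the tree. By (c), it is not the root. If $e$ is generated directly from the root, (c) allows us to apply (ii). Otherwise apply (i) to the line from which $e$ is generated, and then apply (ii).

If there is no such closed contact, the whole graph is a tree and contains no line of $\B$. The defect is then a fragile particle. A flag gains $C\eps^{1/2}$, and so does an additional close particle. A close neighbor in the tree or in $\B$ is treated as in the two cases above, with (iii) in place of (iv).
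\end{proof}

\subsection{Volume estimate for physical diagrams}
For a contact $a$ of a physical diagram, let $\tau_{a,i}$ be the time since its $i$-th input started, and let $\tau_a=\min_i\tau_{a,i}$. Call $a$ \emph{strong} if
\begin{equation}\label{strong}
r_a^2\,\big(\max_i\tau_{a,i}\big)\sum_i\tau_{a,i}|\nn_i|^2\geq\eps^{3/2}.
\end{equation}
Let $V$ now denote the vector of all initial velocities. Conservation of energy gives $\sum_a\tau_ar_a^2\leq T|V|^2$. Therefore, for any $n$ of the contacts and any $\beta'>0$,
\begin{equation}\label{flight}
\prod_a\max(1,b_a)\leq C_{\beta'}^n\,e^{\beta'|V|^2/2}\prod_a\tau_a^{-1/2}.
\end{equation}

\begin{proposition}\label{volume}
Fix a connected physical type and a listing. Suppose it has $p$ particles and $n\leq(\log N)^2$ contacts, of which $\rho$ are not full merges. Fix a set $S$ of contacts. Let $E$ be the set of initial data that realize this type, with speeds at most $R$ and the first particle in a given unit cube, and for which each contact of $S$ is a partial merge, a slow merge or a strong closed contact. Then, for $\beta'=\beta/8$ and $\Xi\geq1$,
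\[
N^p\int_Ee^{-\beta'|V|^2-\Xi\sum_a\tau_a}\,dZ\leq N\,C^n\,\Xi^{-c(n-\rho)}\,\eps^{c|S|}.
\]
\end{proposition}
\begin{proof}
Put $\sigma_a=r_a^2b_a^{D-3}$, so that $\sigma_a\geq b_a^{D-1}$, and put $\kappa=2/(2d-1)$. Divide $E$ into classes. For each merge, fix the dyadic size $y_a$ of $\min(1,\sigma_a)$. For each partial merge, also fix the dyadic size $\bar\tau_a$ of $\tau_a$. We bound the integral $I$ over one class in two ways.

\textbf{Estimate by the flux.} Use half of the Gaussian in \eqref{flight}, applied to the full merges. At each merge, let $w$ be the relative velocities of the centers of mass of the merging components. The decomposition of kinetic energy bounds the other half of the Gaussian by $e^{-c|\bar v|^2}\prod e^{-c|w|^2}$, where $\bar v$ is the mean velocity. We integrate the merges in reverse order.

At a full merge, $u$ is an affine function of $w$ with a fixed invertible linear part. If $\sigma\leq y\leq1$, then $b\leq y^{\kappa/2}$, which confines $w$ to a slab of that width. Thus
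\[
\int\tau^{-1/2}e^{-\Xi\tau}\min(1,b)\,e^{-c|w|^2}\,d\tau\,d\omega\,dw\leq C\,\Xi^{-1/2}y^\kappa
\]
over the class. For a slow merge, $y^\kappa$ can be replaced by $\min(y^\kappa,\eta^d)$.

At a partial merge use \eqref{partial} and $b\leq CR\min(1,b)$. The slab now has width $y^{\kappa/2}/\varrho$. For $d\geq3$ the factor $\varrho^{d-2}$ absorbs $1/\varrho$. For $d=2$ we have $\sigma=r^2b$, so $b\leq\sigma^{2/3}/r$, and $1/r$ is locally integrable in $w$. In both cases the merge contributes at most $CR\lambda\bar\tau y^\kappa$. Therefore
\begin{equation}\label{first}
I\leq NC^n\prod_{\text{full}}\Xi^{-1/2}y_a^\kappa\prod_{\text{partial}}R\lambda\bar\tau_ay_a^\kappa ,
\end{equation}
with the stated improvement at the slow full merges in $S$.

\textbf{Injectivity.} Extend all trajectories freely to $[-1,T+1]$, and fix the positions $Y$ at time $-1$. We claim that the map from $V$ to the final velocities $V^{\rm fin}$ is injective on the given type.

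Consider two realizations with the same $Y$ and $V^{\rm fin}$. Let a free flight have velocity $v$ and duration $\tau$ in the first, and $\tilde v,\tilde\tau$ in the second. Then
\[
\tfrac12(\tau+\tilde\tau)|v-\tilde v|^2=(v-\tilde v)\cdot(\tau v-\tilde\tau\tilde v)-\tfrac12(|v|^2-|\tilde v|^2)(\tau-\tilde\tau).
\]
Sum over all flights and collect the right side by endpoints. The terms at times $-1$ and $T+1$ vanish. At a contact, the terms containing times cancel by conservation of energy. The other terms give $-2\langle b\nn-\tilde b\tilde\nn,X-\tilde X\rangle$, which is nonpositive because the wall is convex. So all velocities agree.

\textbf{Lower bound on the Jacobian.} At a contact, let $P$ be the projection onto $\nn^\perp\cap H$ along $\ker L$ and the incoming velocity. Let $\mathsf K$ be the shape operator of the wall on $\nn^\perp\cap H$, so that $\mathsf K\geq c/\eps_k$. Let $\mathsf R$ be the reflection \eqref{law}. A variation $\delta X$ moves the point of contact by $P\delta X$, modulo translations. Differentiating \eqref{law} gives
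\[
\delta X^+=\mathsf R\,\delta X,\qquad \delta V^+=\mathsf R(\delta V+\Theta\,\delta X),\qquad \Theta=2bP^*\mathsf KP\geq0.
\]
Since $\det PP^*=r^2/b^2$, the product of the $D-1$ nonzero eigenvalues of $\Theta$ is at least $c\sigma\eps_k^{1-D}$.

Follow the listing, evaluating each $\delta x_i$ at the time of the last listed contact of particle $i$, initially at time $0$. Write $\delta X=\mathsf A\,\delta V$. Initially $\mathsf A$ is the identity. Advancing the inputs of $a$ to its time adds $\sum_i\tau_{a,i}\pi_i$ to $\mathsf A$, where $\pi_i$ projects on the $i$-th input. The contact then replaces $\mathsf A$ by $\mathsf R(\mathsf A^{-1}+\Theta)^{-1}\mathsf R$. So $\mathsf A$ stays symmetric, positive and block diagonal over the components. If $\mathsf A_a$ is its value just before $a$, then
\[
\Big|\det\frac{\partial V^{\rm fin}}{\partial V}\Big|=\prod_aJ_a,\qquad J_a=\det(1+\Theta_a\mathsf A_a)\geq1,\qquad \mathsf A_a\geq\sum_i\tau_{a,i}\pi_i .
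\]
Boosting a component with $p'$ particles gives the variation $\delta v_i=w$, $\delta x_i(t)=(1+t)w$. Apply the Cauchy--Schwarz inequality for the form $\mathsf A_a$ to this variation and to a vector $\xi$ supported on one particle of the component. We obtain
\begin{equation}\label{boost}
\langle\xi,\mathsf A_a\xi\rangle\geq c|\xi|^2/p'.
\end{equation}
Finally, $J_a$ is at least $c\sigma_a\eps_k^{1-D}$ times the product of the $D-1$ smallest eigenvalues of the compression of $\mathsf A_a$ to $H$. We distinguish three cases.

$\bullet$ At a full merge, let $p_a$ be the size of the second largest merging component. The entries of a vector in $H$ sum to zero, so \eqref{boost} bounds all these eigenvalues below by $c/p_a$. Hence $J_a\geq cN^{k-1}y_ap_a^{-C}$. At most $p2^{-j}$ merges have $p_a\geq2^j$, so $\prod p_a\leq C^n$.

$\bullet$ At a partial merge, all $2d$ eigenvalues are at least $\tau_a$. By \eqref{boost}, $d$ of them are at least $c/p$. Hence $J_a\geq c\,y_a\eps^{1-2d}\bar\tau_a^dp^{-C}$.

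$\bullet$ At any contact, testing $P\pi_i$ on directions parallel and orthogonal to $\nn_i$ gives
\[
J_a\geq\operatorname{tr}(\Theta_a\mathsf A_a)\geq\frac c\eps\sum_i\tau_{a,i}\Big(b+\frac{r^2|\nn_i|^2}{b}\Big).
\]
For a strong contact this is at least $c\eps^{-1/4}$.

\textbf{Estimate by the Jacobian.} Specify the unit lattice cubes that contain the entries of $Y$ and the contacts. The trajectories have total length at most $C(n+|V|^2)$. So $e^{-\beta'|V|^2/2}$ is at most $C^n$ times a product of factors $e^{-c\,\mathrm{dist}}$ between neighboring cubes along a spanning tree. The sum over all choices of cubes is therefore at most $C^n$.

For each choice, change variables from $(Y,V)$ to $(Y,V^{\rm fin})$ and use $|V^{\rm fin}|=|V|$. This gives
\begin{equation}\label{second}
I\leq NC^n\prod_{\text{full}}y_a^{-1}\prod_{\text{partial}}R^C\lambda\eps^d\bar\tau_a^{-d}y_a^{-1}\prod_{a\in S\text{ closed}}\eps^{1/4}.
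\end{equation}

\textbf{Interpolation.} Multiply \eqref{first} to the power $1-\vartheta$ by \eqref{second} to the power $\vartheta$, where $\vartheta=2/(3d+1)$. The exponent of $y_a$ is $(1-\vartheta)\kappa-\vartheta>0$, and that of $\bar\tau_a$ is $1-(d+1)\vartheta>0$. So the dyadic sums converge. Each partial merge leaves $R^C\eps^{d\vartheta-1/2}$, and $d\vartheta>1/2$. At a slow full merge in $S$, a small part of the exponent of $y_a$ can be exchanged for a power of $\eta$.
\end{proof}

A connected physical type is a tree of bounded degree together with at most $2\rho$ further edges. Hence there are at most $C^nn^{C\rho}$ types with given $n$ and $\rho$.

\section{Elimination of repeated recollisions}\label{sec:recoll}

\begin{proposition}\label{splits}
For every $A_1$ there is $\Gamma$ such that the following holds with probability $1-O(N^{-1})$. If two true collisions have histories with at most $A_1\log N$ contacts each, then the union of these histories has at most $\Gamma$ splits.
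\end{proposition}
\begin{proof}
\textit{Step 1: Reduction.} Take a counterexample whose union is as small as possible. Removing its latest contact leaves a union of at most four histories, any two of which have at most $\Gamma$ splits. So the counterexample has at most $6\Gamma+3$ splits. Pass to a component with more than $\Gamma/2$ splits, and reverse time. The reversal preserves energy and Lebesgue measure.

In the reversed diagram, the former splits are the contacts with at least two non-initial inputs. Call them \emph{knots}, and call the other contacts \emph{plain}. Each plain contact has exactly one parent, except for at most two which have none. Choose one input of each of these as a starting line. At most one knot is a full merge.

Fix a listing for each type, and sum Proposition \ref{volume} over types and over the cubes in $|x|\leq2N^3$. This gives $G$, depending on $A_1$ but not on $\Gamma$, with the following property. Outside an event of probability $O(N^{-1})$, at most $G$ knots are merges or are strong. We restrict to such diagrams.

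\textit{Step 2: Many plain contacts lead to knots.} Let $q$ be the number of inputs of knots that are not outputs of knots. The knots and the flights between them describe at most $q$ particles, which enter and leave at no more than $2q$ times. Between these times they follow the dynamics of Subsection \ref{sub:dyn}. By Lemma \ref{BFK}, $q\to\infty$ as $\Gamma\to\infty$.

A plain contact is a \emph{feeder} if one of its outputs is an input of a knot. It is \emph{tight} if such a knot occurs within time $\eta$ after it. There are at least $(q-G)/3$ feeders.

\textit{Step 3: Parameters.} We parametrize the diagram by its starting lines, by $t$, $\omega$ and the velocities of the new particles at each plain contact, and by the variables of \eqref{partial} at each knot with an initial input. A line depends only on the parameters of its ancestors.

Select a bounded number of plain contacts, and use their data $(t,\omega,u)$ as parameters. Apply \eqref{flight} to the unselected plain contacts whose parent is also unselected and plain. At the boundedly many other plain contacts use $b\leq CR$. The resulting majorant does not depend on the selected data. Its integral over the other parameters is at most $N^{A_2}$, where $A_2$ does not depend on $\Gamma$.

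It is therefore enough to prove the following for an arbitrary integer $g$ and all large $\Gamma$. We can select contacts so that, with the other parameters fixed, their data lie in a set of measure at most $\eps^{cg+o(1)}$. The choices and cases below cost only a power of $\log N$.

\textit{Step 4: Many tight feeders.} Suppose that the number of tight feeders is large in terms of $g$ and $G$. If $g+1$ of them occur in a time interval of length $10\eta$, select those and we are done. Otherwise we can select $g$ of them, at mutual time distances at least $5\eta$, such that the earliest knot fed by each is closed and not strong.

Take the selected feeders in order of time. Let $a$ be one of them, and let $a_*$ be its earliest knot. Given the data of the earlier ones, we show that the data of $a$ lie in a negligible set.

$\bullet$ If all inputs of $a_*$ are outputs of $a$, use Lemma \ref{spread}(iv).

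$\bullet$ Suppose that another input starts at a contact $a'$ later than $t_a-\eta$. Then $|t_a-t_{a'}|\leq\eta$. If $a'$ does not descend from $a$, the time $t_{a'}$ is already determined. If it does, then $a$ has a child before $a_*$. That child is plain, and its time is a fixed parameter within $\eta$ of $t_a$. In both cases $t_a$ lies in a given interval of length $2\eta$.

$\bullet$ Otherwise the other inputs start before $t_a-\eta$ and are already determined. By Lemma \ref{spread}(i) we may assume $r_{a_*}\geq\eta$. Since \eqref{strong} fails, $\sum_i\tau_{a_*,i}|\nn_i|^2\leq\eps^{6/5}$. These other inputs therefore have $|\nn_i|\leq\eps^{1/2}$. Recall that $|\nn|=1$ and $\sum_i\nn_i=0$. So $a_*$ is ternary, two of its inputs are outputs of $a$, and $t_{a_*}-t_a\leq C\eps^{6/5}$.

On the wall, the equation $\nn_i=0$ forces the other two particles to be at distance $c_L\eps$, where $c_L>0$ depends only on $L$. At time $t_a$, two particles of $a$ are thus at distance $(c_L+O(R\eps^{1/5}))\eps$. This is impossible if $a$ is binary. It is negligible if $a$ is ternary, because their squared distance is $\eps^2$ times a nonconstant quadratic function of $\omega$.

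\textit{Step 5: Few tight feeders.} Join each plain contact to its plain children. In this forest, keep only the contacts that are feeders or have a feeder as a descendant. The leaves are feeders.

If there are $3g$ leaves that are not tight, call each of them a block. Otherwise the number of leaves is bounded in terms of $g$ and $G$, so the forest consists of boundedly many unbranched paths. For $\Gamma$ large, we can then choose $3g$ disjoint blocks of $3d$ consecutive contacts inside these paths, each containing a feeder and no tight feeder.

For each block, take the first listed knot that it feeds. Keep $g$ blocks for which these knots are distinct, order them by these knots, and select their contacts. At each of these knots, choose an input $e$ coming from the block and another non-initial input $\gamma$. They are close at a time at least $\eta$ after $e$ starts.

Suppose that the blocks are leaves. The line entering a block depends only on earlier blocks. The same holds for $\gamma$, unless it comes from this block. Lemma \ref{spread}(ii) or (iii) gives a factor $\eps^c$ for each block.

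Suppose that the blocks have length $3d$. Let $\Sigma$ be the sum of the increments \eqref{increment} along the path through a block. Choose $d$ consecutive contacts of the block at which neither $e$ nor $\gamma$ starts, and let $\Delta_1,\dots,\Delta_d$ be their velocity increments. Each $\Delta_i$ takes all values in $\R^d$, so their determinant is a nonzero analytic function. For any $c'>0$, the event that it is at most $\eps^{c'}$ in absolute value gains a power of $\eps$.

On the complement write $u_i=\ell_i\hat u_i$ with $|\hat u_i|=1$. By \eqref{increment}, the map $(\ell_i,t_i)_{i\leq d}\mapsto\Sigma$ is injective. Its Jacobian is $\det(\Delta_1,\dots,\Delta_d)^2/\prod\ell_i$. At a cost $R^C\eps^{-2c'}$ we can therefore use $\Sigma$ as a parameter, and we fix it. The line leaving the block then depends only on the line entering it. So the remaining variables of the block affect no knot listed before its first knot.

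Generate the part of the block before the $d$ chosen contacts from the entering line, and the part after them from the leaving line. If $e$ and $\gamma$ start at the same contact, use Lemma \ref{spread}(iii). Otherwise one of them is generated at a contact of the block on which the other does not depend, and (ii) applies. For $c'$ small, each block gains $\eps^c$. Integrating the blocks in reverse order completes the proof.
\end{proof}

\section{Approximation of the kinetic equation}

\subsection{Free segments}
Fix an odd integer $m$, and put
\[
\Lambda=(\log N)^{2/3},\qquad \Lambda_0=(\log\log N)^2,\qquad K_j=\Lambda\Lambda_0^{3(m-j)}\quad(1\leq j\leq m).
\]
All $K_j$ are $o(K_*)$.

\begin{definition}
A \emph{candidate of level $j$} for a segment $\gamma$ consists of one or two disjoint collision trees, with at most $K_j$ contacts each. Their roots must form with $\gamma$ a contact that is not slow, at a time interior to $\gamma$. The trees are observed until that time.

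Every segment is \emph{$1$-free}. A segment is \emph{$(j+1)$-free} in a configuration $\Omega$ if it has no candidate $\mathcal C\subset\Omega$ of level $j$ that is $j$-free in $\Omega\setminus\mathcal C$. A family of segments is $j$-free if all its members are.

A \emph{chain} is a sequence of pairwise disjoint candidates of consecutive decreasing levels, each for a segment of the preceding one.
\end{definition}

Adding a particle can change whether $\gamma$ is $j$-free only if that particle belongs to a chain starting at $\gamma$.

\subsection{The Kaniel--Shinbrot iteration}
Define $Q_N^+$ and $\nu_N$ like $Q^+$ and $\nu$, with two changes. Slow contacts are omitted, and each factor is evaluated at the position of its particle in the contact, which is close to $x$. Put $g_0=0$. For a family $\mathcal S$ of segments, and for $z=(x-tv,v,\theta)$, set
\[
\mathcal D_j(\mathcal S)=\exp\Big(-\sum_{\gamma\in\mathcal S}\int_\gamma\nu_N(g_{j-1})\Big),\qquad g_j(t,x,v,\theta)=\int_{|\K|\leq K_j}\mathcal D_j(\K)\,w_z(d\K).
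\]
Here the trees are completed before $t$ and observed until $t$.

Let $G_j^\zeta$ be the same integral over trees of all sizes, with the extra factor $e^{\zeta|\K|}$. Decomposing a tree at its last contact shows that $G_j^\zeta$ is the minimal nonnegative mild solution of
\begin{equation}\label{KS}
\big(\partial_t+v\cdot\nabla_x+\nu_N(g_{j-1})\big)G=e^\zeta Q_N^+(G),\qquad G(0)=f_0 .
\end{equation}
We use the norms $\|h\|_t=\sup e^{\beta(2-t/T)|v|^2/4}|h(t)|$.

\begin{lemma}\label{kinetic}
There are $\zeta,C_1>0$ with the following property. For every $\delta>0$, all large $m$, all large $N$ and $j\in\{m-1,m\}$,
\[
\sup_{t\leq T}\|g_j-f\|_t\leq\delta,\qquad \sup_{t\leq T}\|G_j^\zeta\|_t\leq C_1 .
\]
\end{lemma}
\begin{proof}
By conservation of energy, each multilinear gain or loss term preserves a Gaussian bound up to a factor $C(1+|v|)$. Between times $t'<t$, the decrease of the weight absorbs this factor at a cost $C(t-t')^{-1/2}$. We use this together with Gronwall's inequality for that kernel.

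Applied to $f(t,x+h,\cdot)-f(t,x,\cdot)$, this shows that $f$ is uniformly continuous in $x$ in these norms. Hence $Q_N^+(f)\to Q^+(f)$ and $\nu_N(f)f\to\nu(f)f$. Put $C_1=2M+2$. Dropping the damping in \eqref{KS}, we find $\tau>0$ such that, for $\zeta\leq1$ and every $j$,
\begin{equation}\label{local}
\|G_j^\zeta\|_t\leq C_1/2\quad\Longrightarrow\quad\|G_j^\zeta\|_{t'}\leq C_1\quad\text{for }t\leq t'\leq t+\tau .
\end{equation}
On any initial interval where $G_j^\zeta$ and $g_{j-1}$ are bounded by $C_1$, subtracting \eqref{BE} from \eqref{KS} gives
\begin{equation}\label{stability}
\|G_j^\zeta-f\|_t\leq C\zeta+o(1)+C\int_0^t\frac{\|G_j^\zeta-f\|_{t'}+\|g_{j-1}-f\|_{t'}}{\sqrt{t-t'}}\,dt'.
\end{equation}

Let $e_j(t)=\sup_{m\geq j}\limsup_N\sup_{t'\leq t}\|g_j-f\|_{t'}$. Suppose that $e_j(t)\to0$ as $j\to\infty$, which is true for $t=0$. Apply \eqref{local} and \eqref{stability} alternately, in steps of length $\tau$. If $\zeta$ is a small constant and $j$ is large, we obtain $\|G_j^\zeta-f\|\leq1$ on $[0,t]$. Therefore $\|G_j^\zeta\|\leq C_1$ on $[0,t+\tau]$.

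On this longer interval, $\|G_j^0-g_j\|\leq C_1e^{-\zeta K_j}=o(1)$. By \eqref{stability} with $\zeta=0$, the bounded function $e=\limsup_je_j$ satisfies $e(t')\leq C\int_0^{t'}(t'-t'')^{-1/2}e(t'')\,dt''$. So it vanishes on $[0,t+\tau]$. Finitely many steps reach $T$.
\end{proof}

From now on $\zeta$ is fixed, and $m$ is large enough for Lemma \ref{kinetic} to hold with some $\delta\leq1$.

\subsection{The probability of being free}
Let $D_yF=F(\Pi+y)-F(\Pi)$. The covariance identity for Poisson processes \cite[Theorem 20.2]{LP} states that, for bounded functionals,
\begin{equation}\label{cov}
\operatorname{Cov}(F,F')=\int_0^1\!\!\int Nf_0(y)\,\E\big[D_yF(\Pi)\,D_yF'(\Pi_\sigma)\big]\,dy\,d\sigma .
\end{equation}
Here $\Pi_\sigma$ keeps each point of $\Pi$ with probability $\sigma$ and adds an independent Poisson process of intensity $(1-\sigma)Nf_0$. Both $\Pi$ and $\Pi_\sigma$ are contained in a Poisson process $\widetilde\Pi$ of intensity $2Nf_0$.

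\begin{lemma}\label{mean}
For $j\leq m$, uniformly over segments $\gamma$ and roots $z$,
\[
\big|\Prob(\gamma\text{ is $j$-free})-\mathcal D_j(\gamma)\big|\leq\eps^c,\qquad \int_{|\K|\leq K_1}\big|\Prob(\K\text{ is $j$-free})-\mathcal D_j(\K)\big|\,w_z(d\K)\leq\eps^c .
\]
Freeness refers to $\Pi$, and the segments of $\K$ may be cut off at any time.
\end{lemma}
\begin{proof}
Let $F_i$ be the indicators that segments $\gamma_i$ are free, at any levels. By \eqref{cov},
\begin{equation}\label{factor}
\Big|\E\prod_iF_i-\prod_i\E F_i\Big|\leq\sum_{i<i'}\int Nf_0(y)\,\Prob\big(y\text{ lies in chains from }\gamma_i\text{ and }\gamma_{i'}\text{ in }\widetilde\Pi+y\big)\,dy .
\end{equation}
If the segments belong to one connected diagram, two such chains close a cycle. By Proposition \ref{small}, the first estimate therefore implies the second.

We prove the first by induction, the case $j=1$ being trivial. Let $S(t)$ be the probability that $\gamma$, cut off at time $t$, is $(j+1)$-free. Count the earliest $j$-free candidate $\mathcal C$ by the Mecke formula. Its particles can create another candidate, or change the status of one, only if a chain beginning with that other candidate uses a particle of $\mathcal C$. This closes a cycle, so it has weight at most $\eps^c$. Ties with candidates disjoint from $\mathcal C$ have measure zero.

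Now apply \eqref{factor} to $\gamma$, cut off at the time of $\mathcal C$, and to the segments of $\mathcal C$. The candidates have total weight $N^{o(1)}$, so the induction hypothesis gives
\[
1-S(t)=\int^tS(t')\,\nu_N(g_j)(t',\gamma(t'))\,dt'+O(\eps^c),
\]
where the integral starts at the beginning of $\gamma$. Since $\nu_N(g_j)\geq0$, the solution differs from $\exp(-\int^t\nu_N(g_j))$ by at most twice the supremum of the error.
\end{proof}

Fix an integer $B$. Let $\K^\circ$ be the segments of $\K$, cut off at time $\eta$ before its last contact. It is empty if $|\K|=0$. Put
\[
\widetilde w_z=e^{\beta|v|^2/8+\zeta|\K|}\,1_{|\K|\leq B}\,w_z,\qquad h_z=\widetilde w_z\{\K:\ \K^\circ\text{ is $m$-free in }\Pi\}.
\]
By conservation of energy, $\widetilde w_z$ has total mass at most $C_B$. Its density with respect to the product of the measures $\bar\mu$ is at most $R^{C_B}$.

\begin{lemma}\label{concentration}
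There is $C_2$, independent of $B$, such that $\sup_z\Prob(h_z>C_2)=O(N^{-p})$ for every $p$.
\end{lemma}
\begin{proof}
Since $\nu_N(g_{m-1})\leq CR$, the cutoff changes $\mathcal D_m$ by a factor $1+o(1)$. Lemmas \ref{kinetic} and \ref{mean} give
\[
\E h_z\leq e^{\beta|v|^2/8}\Big(f_0(z)+2e^\zeta\int_0^TQ_N^+(G_m^\zeta)(t,y+tv,v,\theta)\,dt\Big)+o(1)\leq C .
\]
Let $F=h_z-\E h_z$. Let $I(y)$ be the $\widetilde w_z$-measure of the trees for which the particle $y$ lies in a chain from $\K^\circ$ in $\widetilde\Pi+y$. Put $U_p=\int Nf_0I^p$. Applying \eqref{cov} to $F^{2p-1}$ and $F$, and then Young's inequality, we obtain
\[
\E F^{2p}\leq C_p\,\E\big[U_2F^{2p-2}+U_{2p}\big],\qquad\text{hence}\qquad \E F^{2p}\leq C_p\big(\E U_2^p+\E U_{2p}\big).
\]
Both terms on the right count $2p$ independent trees with one chain each. At least $p$ of the chains contain a particle of an earlier chain. Integrate in reverse order by Proposition \ref{small}, taking for $\B$ the particles of the earlier chains. This gives $\E F^{2p}\leq\eps^{cp}$, and Markov's inequality finishes the proof.
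\end{proof}

\subsection{Comparison with the particle dynamics}
A collision tree, observed until some time, is \emph{true} if its particles belong to the gas, its contacts are true collisions, and no other true collision occurs on its segments.

\begin{lemma}\label{compare}
Let $U\subset\Pi$, and let $j$ be even. Let $\mathcal C_j\subset\Pi\setminus U$ consist of one or two disjoint collision trees, and suppose it is $j$-free in $\Pi\setminus(U\cup\mathcal C_j)$ but not true. Then it continues to a chain $\mathcal C_j,\dots,\mathcal C_i$ in $\Pi\setminus U$, with $i\geq2$, for which one of the following holds.
\begin{enumerate}[(i)]
\item $\mathcal C_i$ contains a fragile particle.
\item A true collision $a$ occurs inside a segment of $\mathcal C_i$. Its history has more than $K_{i-1}$ contacts, or has a slow contact, or contains a particle of $U$, or its union with the chain has a cycle.
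\end{enumerate}
\end{lemma}
\begin{proof}
If $\mathcal C_j$ has no fragile particle, all its particles belong to the gas by Lemma \ref{thinning}. Their first deviation from the segments is a true collision $a$. If (ii) fails for $a$, the histories of its other inputs form a true candidate $\mathcal C_{j-1}$, disjoint from $U\cup\mathcal C_j$.

Since $\mathcal C_j$ is $j$-free, this candidate is not $(j-1)$-free. In particular $j\geq4$, and one of its segments has a $(j-2)$-free candidate $\mathcal C_{j-2}$ among the remaining particles. That candidate cannot be true, since it would cause a collision inside a segment of $\mathcal C_{j-1}$. Repeat the argument with $\mathcal C_{j-2}$. A later history that shares a particle with an earlier member of the chain closes a cycle, so it falls under (ii).
\end{proof}

\section{Size of collision histories}\label{sec:webs}

\subsection{Webs}
\begin{definition}
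A \emph{link} is a connected diagram in $\Pi$ with between $1$ and $K_*$ contacts, none of them slow. A \emph{web} is a collection of $q\geq1$ histories of true collisions and of links with $l\geq0$ contacts in total, whose union is connected. Its \emph{body} is the union of the histories. We use three quantities:
\begin{itemize}
\item the \emph{size} $n$, which is the number of contacts of the body;
\item the \emph{cost} $\chi=\Lambda q+\Lambda_0l$;
\item the largest number $\varsigma$ of slow merges in a listing of the body.
\end{itemize}
An \emph{enlargement} produces a new web by adding at most one link and the history of one true collision, which is not later than the last collision of the body. It must increase $\varsigma$, or increase $n$ by at least $\Lambda_0$ times the increase of $\chi$. A web is \emph{saturated} if it has no enlargement.
\end{definition}

Put $\Lambda_1=\Lambda+\Lambda_0K_*=o(\log N)$. An enlargement adds at most $\Lambda_1$ to the cost. Consequently
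\begin{equation}\label{monotone}
\chi-n/\Lambda_0-\varsigma\Lambda_1\quad\text{does not increase under enlargements.}
\end{equation}
When counting webs, we identify those with the same body, the same link contacts and the same $q$ and $l$.

\begin{proposition}\label{count}
Fix $A_1$ and $\Gamma$. Consider webs with given $n,q,l,\varsigma$, where $n,\chi\leq A_1\log N$. Require that the body has at most $\Gamma q^2$ splits, and that some particle starts in a given unit cube.
\begin{enumerate}[(i)]
\item The expected number of these webs is at most $NC^ne^{o(\chi)}\eps^{c\varsigma}$.
\item The expected number of saturated ones is at most $Ne^{-\zeta n/2+o(\chi)}\eps^{c\varsigma}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Since $q\leq\chi/\Lambda$ and $\chi\leq A_1\log N$, we have
\begin{equation}\label{cheap}
(\log N)^{C(\Gamma q^2+l)}=e^{o(\chi)}.
\end{equation}
The body has at most $q$ components. In any listing, at most $2\Gamma q^2$ of its contacts are not full merges. So there are $C^ne^{o(\chi)}$ types of webs. For each type, choose the set of $\varsigma$ slow merges, in at most $n^\varsigma$ ways, and fix a listing in which they are merges.

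\textbf{Proof of (i).} Treat each component of the body, and each particle outside it, as a rigid object that can be translated. Integrate these translations along a listing of the link contacts, as in Subsection \ref{sub:listing}. This removes all factors $N$ but one, at a cost bounded by \eqref{cheap}. Then apply Proposition \ref{volume} with $\Xi=1$ to each component.

\textbf{Proof of (ii).} \textit{Step 1: The core and the pieces.} In the body, mark the contacts without children, the splits, the slow contacts, the first contact of each particle that belongs to a link, and the contacts whose history has more than $B$ contacts. The \emph{core} consists of the marked contacts and their descendants. Let $n'$ be its number of contacts.

The other contacts form disjoint true collision trees with at most $B$ contacts each. We call them \emph{pieces}, and we include the trees with no contact. Their roots are the initial lines of the core, so there are at most $3n'$ pieces.

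The core contacts that have no parent in the core number at most $n/B+\varsigma+o(\chi)$. Indeed, those marked because of their history have disjoint histories, and the slow ones are merges in every listing. Join every other core contact to its latest parent. The resulting forest has at most $n/B+\varsigma+o(\chi)$ leaves, because it branches only at splits. With flights computed in the core, this gives
\begin{equation}\label{paths}
\sum_{a\in\text{core}}\tau_a\leq T\big(n/B+\varsigma+o(\chi)\big).
\end{equation}

\textit{Step 2: A piece that is not free has a defective extension.} Let $U$ be the set of particles of the web. Suppose that a piece $\K$ is such that $\K^\circ$ is not $m$-free in $\Pi\setminus U$. It then has an $(m-1)$-free candidate, which is not true because $\K$ is true. Lemma \ref{compare} gives a chain ending at some level $i$. All contacts involved precede the last contact of $\K$ by at least $\eta$. Take for $\B$ the lines of the web outside $\K$. In case (i) of the lemma, the chain is a defective extension.

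In case (ii), $\K$ and the chain form a link with at most $3K_i$ contacts. Note that $K_{i-1}\geq\Lambda_0(\Lambda+3\Lambda_0K_i)$. By saturation, the history of $a$ has at most $K_{i-1}$ contacts outside the body. Moreover, none of them is a slow merge when they are listed after the body. List these contacts first, and then the remaining contacts of the chain. This is an extension of $\K$. Each alternative in (ii) now implies that it has a cycle or uses a line of $\B$, so it is defective.

\textit{Step 3: Integration of the pieces.} Apply the Mecke formula to $U$, and fix the initial lines of the core and the particles of the links. The pieces are then independent, with measures $w_z$ determined by their roots. The set $\Pi\setminus U$ becomes an independent copy of $\Pi$. Replacing each $w_z$ by $\widetilde w_z$ extracts the factor $e^{-\zeta(n-n')}e^{-\beta|V|^2/8}$, where $V$ are the initial velocities of the core. Fix $\delta_1>0$.

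Suppose that at most $\delta_1n$ pieces are not free. Sum over the set of these pieces, and bound the mass of each by $C_B$. The free pieces contribute $\E\prod h_z$. Since $h_z\leq C_B$ and $n'\leq A_1\log N$, Lemma \ref{concentration} bounds this expectation by $C_2^{3n'}+1$. The total is at most $C^{n'}C_B^{\delta_1n}$, with $C$ independent of $B$.

Suppose that more than $\delta_1n$ pieces are not free, and choose a defective extension for each. Each extension, together with a possible close neighbor, uses non-root lines of at most $CK_*$ other pieces. A directed graph with out-degrees at most $CK_*$ has an independent set containing a fraction $c/K_*$ of its vertices. So we can choose at least $c\delta_1n/K_*$ of these pieces whose extensions use no non-root line of another chosen piece.

Fix the unchosen pieces. Integrate the chosen ones in reverse order by Proposition \ref{small}. Here $\B$ consists of the fixed lines and the new particles of the earlier extensions. The total is at most $(2C_B)^{3n'}\eps^{c\delta_1n/K_*}\leq1$, since $K_*=o(\log N)$.

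\textit{Step 4: Integration of the core.} Integrate the links as in (i). Insert the factor $e^{-\Xi\sum\tau_a}$, paying for it by \eqref{paths}, and apply Proposition \ref{volume} to each component of the core. The expected number of saturated webs is at most
\[
N\,e^{-\zeta n}\,C_B^{\delta_1n}\,e^{\Xi Tn/B}\,e^{o(\chi)}\,\eps^{c\varsigma}\sum_{n'\geq1}(C\,\Xi^{-c})^{n'},
\]
where $C$ and $c$ do not depend on $B$ or $\Xi$. Choose $\Xi$ so that $C\,\Xi^{-c}\leq1/2$. Then choose $B$ so that $\Xi T/B\leq\zeta/4$, and finally $\delta_1$ so that $C_B^{\delta_1}\leq e^{\zeta/4}$.
\end{proof}

\subsection{The first passage argument}
\begin{proposition}\label{size}
There are $A$ and $\Gamma$ such that the following holds with probability $1-O(N^{-1})$, where $n_0=A\log N$. Every web of cost at most $n_0$ has size less than $n_0$. Moreover, successive enlargements turn it into a saturated web with $n,\chi\leq12n_0$ and with at most $\Gamma q^2$ splits in its body.
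\end{proposition}
\begin{proof}
Take $A=4(3d+3)/\zeta$ and $A_1=12A$, and let $\Gamma$ be given by Proposition \ref{splits}. A split of a body is a split of the union of two of its histories. Sum Proposition \ref{count} over its parameters and over the cubes in $|x|\leq N^3$. With probability $1-O(N^{-1})$, every web with $n\leq12n_0$ and $\chi\leq2n_0$ has the following properties:
\begin{enumerate}[(a)]
\item its body has at most $\Gamma q^2$ splits;
\item $\varsigma$ is bounded by a constant;
\item if it is saturated, then $n<n_0$.
\end{enumerate}
The rest of the argument is deterministic. Let $t_*$ be the first time at which the collisions so far produce a web with $\chi\leq n_0$ and $n\geq n_0$. If there is no such time, put $t_*=T$. We claim that every web whose body ends by time $t_*$ satisfies
\begin{equation}\label{linear}
n\leq4n_0+4\chi .
\end{equation}

Suppose first that the body ends before $t_*$. Regard the histories and links as vertices, weighted by their costs, and join those that share a particle. Each weight is $o(n_0)$. In a rooted spanning tree, take a lowest vertex whose proper descendants weigh at least $n_0/4$. Some of the subtrees of its children have total weight between $n_0/4$ and $2n_0/3$. Together with this vertex they form a connected part of cost at most $n_0$. Remove these subtrees and repeat. This covers the web by at most $1+4\chi/n_0$ such parts, each of size less than $n_0$. So $n\leq n_0+4\chi$.

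If the body contains a collision at time $t_*$, replace its history by the histories of its parents. The size drops by one, the cost grows by at most $2\Lambda$, and at most three connected parts remain. Applying the previous bound to each part proves \eqref{linear}.

Now take a web of cost at most $n_0$ whose body ends by time $t_*$, and enlarge it repeatedly. As long as $\chi\leq2n_0$, we have $n\leq12n_0$ by \eqref{linear}. Then (b) and \eqref{monotone} give $\chi\leq n_0+o(n_0)$. One enlargement adds only $o(n_0)$ to the cost, so the cost never exceeds $2n_0$. Each enlargement increases $n$, so the process ends at a saturated web. By (c), its size is less than $n_0$. Hence no web with $\chi\leq n_0$ and $n\geq n_0$ exists, and $t_*=T$.
\end{proof}

A single history is a web of cost $\Lambda$. This proves the last assertion of Theorem \ref{main}.

\section{Convergence proof}

Fix $s$, a ball $\mathcal O\subset\R^d$ and $\delta\in(0,1)$. Choose $m$ by Lemma \ref{kinetic}, and choose $B'$ with $C_1e^{-\zeta B'}\leq\delta$. All estimates in this section are uniform in $t\in[0,T]$.

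Consider the collision trees in $\Pi$ with at most $B'$ contacts, observed until $t$, whose root is in $\mathcal O$ at time $t$. Let $\mathcal N$ be their number. Call such a tree $\K$ \emph{good} if it is $(m-1)$-free in $\Pi\setminus\K$. By Subsection \ref{sub:listing}, $\E\mathcal N^p\leq N^pR^{C_{p,B'}}$ for every $p$.

\subsection{Good trees are true}
\begin{lemma}\label{false}
The number $\mathcal N'$ of good trees that are not true satisfies $\E\mathcal N'\leq Ne^{-\Lambda}$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{compare} to such a tree $\K$, with $U=\emptyset$. In case (i) we obtain a defective extension with $\B=\emptyset$. The same is true in case (ii) if the history of $a$ has at most $K_{i-1}$ contacts and no slow merge in its chronological listing. By Proposition \ref{small}, these trees contribute at most $N\eps^c$.

Otherwise $\K$, the chain and the history of $a$ form a web with $\chi\leq\Lambda_1$ and $\chi\leq n/\Lambda_0+\varsigma\Lambda_1$. On the event of Proposition \ref{size}, enlarge it to a saturated web. The last inequality persists by \eqref{monotone}, and $\chi\geq\Lambda$. For such parameters, the bound in Proposition \ref{count}(ii) is at most $Ne^{-2\Lambda}$.

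The parameters, the cube and the root of $\K$ among the lines of the web can be chosen in $(\log N)^C$ ways. By the Cauchy--Schwarz inequality, the exceptional event of Proposition \ref{size} contributes at most $N^{1/2+o(1)}$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $\Phi_N$ be $N^{-s}$ times the density of the roots, at time $t$, of $s$-tuples of disjoint good trees. We compute it by the Mecke formula.

Suppose that a chain from one tree uses a particle of another tree, or that chains from two different trees share a particle. The resulting diagram has fewer than $s$ components and no slow contact. By Subsection \ref{sub:listing}, these diagrams contribute $N^{-1+o(1)}$ to the $L^1$ norm. Hence \eqref{factor} and Lemma \ref{mean} give
\[
\big\|\Phi_N-g^{\otimes s}\big\|_{L^1(x_1,\dots,x_s\in\mathcal O)}=o(1),
\]
where $g$ is the part of $g_{m-1}(t)$ coming from trees with at most $B'$ contacts. By Lemma \ref{kinetic}, $\|g-f\|_t\leq2\delta$.

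The tuples containing a tree that is not true have mass at most
\[
sN^{-s}\,\E\big[\mathcal N'\mathcal N^{s-1}\big]\leq sN^{-s}(\E\mathcal N')^{1/2}(\E\mathcal N^{2s-1})^{1/2}=o(1),
\]
by Lemma \ref{false}. The roots of disjoint true trees are distinct particles of the gas, and each particle has only one true history. So the remaining part of $\Phi_N$ is at most $F_N^{(s)}(t)$. Since $\delta$ is arbitrary,
\begin{equation}\label{lower}
\lim_{N\to\infty}\ \sup_{t\leq T}\big\|\big(f(t)^{\otimes s}-F_N^{(s)}(t)\big)_+\big\|_{L^1(x_1,\dots,x_s\in\mathcal O)}=0 .
\end{equation}

It remains to remove the restriction to $\mathcal O$. Since $\int F_N^{(s)}\leq1$, \eqref{lower} gives $\int f(t)\leq1$. Let $0\leq\psi\leq1$ be smooth, equal to $1$ on the unit ball and supported in the ball of radius $2$. The collisional operators conserve mass. Splitting the velocities at $|v|=\log r$, we find for large $r$
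\[
\Big|\frac d{dt}\int f\,\psi(x/r)\Big|\leq\frac Cr\int_{|x|\leq2r}|v|f\leq\frac Cr\Big(\log r+r^de^{-c(\log r)^2}\Big).
\]
The right side tends to $0$. Thus $\int f(t)=1$, and the mass of $f(t)$ outside a large ball is small uniformly in $t$. So \eqref{lower} holds on the whole space. Finally, $\int F_N^{(s)}(t)\leq\int f(t)^{\otimes s}$ implies
\[
\big\|F_N^{(s)}(t)-f(t)^{\otimes s}\big\|_{L^1}\leq2\,\big\|\big(f(t)^{\otimes s}-F_N^{(s)}(t)\big)_+\big\|_{L^1},
\]
which completes the proof. \qed

\end{document}
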